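\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\db}{\bar\partial}
\newcommand{\tf}{\tilde f}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On complex geodesics and twistors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real analytic strictly pseudoconvex CR 3-manifolds are the infinity of a complete selfdual Einstein metric of signature $(2,2)$. They are the boundaries of the complex surfaces on which Lempert's theory of stationary discs holds, for example the strongly convex domains, and the metric lives on the space of complex geodesics. The proof rests on a Monge--Amp\`ere equation for the dual Kobayashi metric, valid in every dimension.
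\end{abstract}
\maketitle

\section*{Introduction}

A real analytic conformal 3-manifold is the infinity of a germ of selfdual Einstein metric, by a theorem of LeBrun \cite{LeB82}. Biquard \cite{Biq07} proved the analogue for a real analytic strictly pseudoconvex CR 3-manifold $Y$, with contact form $\eta$ and Levi metric $\gamma$. His metric has the behaviour
\begin{equation}\label{eq:ach}
 g\sim\frac{dx^2+\eta^2}{x^2}+\frac{\gamma}{x}
\end{equation}
and is defined on both sides of $Y=\{x=0\}$. It is Riemannian for $x>0$. For $x<0$ it is neutral, that is, of signature $(2,2)$, and we call this germ $g_Y$. For the standard sphere, the two sides extend to the Bergman metric of the ball and to a symmetric metric on the complement of the closed ball in $\C P^2$.

Thus there is no local obstruction, and the problem is to find the global one: for which $Y$ does the germ extend to a complete metric? On the Riemannian side there are explicit examples \cite{Hit95,CS04}, and the answer is known near the standard sphere \cite{Biq05}. The formal theory has been extended to smooth $Y$ by Marugame \cite{Mar19}. On the neutral side the equation is not elliptic, and we know of no earlier complete example other than the standard one.

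This article solves the problem on the neutral side, with no smallness assumption. A \emph{filling} of $Y$ is a connected, oriented, real analytic, neutral selfdual Einstein 4-manifold which contains a collar $Y\times(0,\eps_0)$ carrying $g_Y$, and in which each $Y\times(0,\eps)$ has compact complement.

The answer is expressed by holomorphic discs. Let $\bar\Omega$ be a compact connected complex manifold of dimension $n\geq2$, with smooth strictly pseudoconvex boundary $Y$ and defining function $\rho$. Let $\Delta$ be the unit disc. Following Lempert \cite{Lem81}, a \emph{stationary disc} is a holomorphic map $u=(f,\tf):\Delta\to T^*\Omega$, smooth up to the boundary, with $f$ nonconstant, such that
\begin{equation}\label{eq:stat}
 f(\zeta)\in Y,\qquad \tf(\zeta)\in\R_{>0}\,\zeta\,\partial\rho(f(\zeta))\qquad\text{for }|\zeta|=1 .
\end{equation}
This notion is preserved when $\tf$ is multiplied by a positive constant, and under the reparametrizations
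\begin{equation}\label{eq:rep}
 u\longmapsto\big(f\circ\phi,\ (\tf\circ\phi)/\phi'\big),\qquad \phi\in\operatorname{Aut}\Delta .
\end{equation}
We call $\Omega$ a \emph{Lempert manifold} if it carries a family of stationary discs $u_\xi=(f_\xi,\tf_\xi)$, indexed by $\xi\in T^*\Omega-0$, with $u_\xi(0)=\xi$, which is smooth in $(\xi,\zeta)$ up to $|\zeta|=1$ and stable under these two operations. Smooth strongly convex domains of $\C^n$, and more generally strongly linearly convex ones, are examples (Lemma \ref{lem:convex}). We write $\kappa$ for the Kobayashi metric and $\kappa^*$ for its dual norm. A \emph{complex geodesic} is a holomorphic map $f:\Delta\to\Omega$ with $\kappa(f'(\zeta))=(1-|\zeta|^2)^{-1}$ for all $\zeta$.

\begin{theo}\label{th:1}
Let $Y$ be a compact, connected, real analytic, strictly pseudoconvex CR 3-manifold. The following are equivalent:
\begin{enumerate}
\item $Y$ has a filling whose null geodesics are complete;
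\item $Y$ has a geodesically complete filling;
\item $Y$ is the boundary of a Lempert surface $\Omega$.
\end{enumerate}
In this case $\Omega$ is Stein and diffeomorphic to a ball, and its Kobayashi indicatrices are strongly convex. The filling in (1) is unique: it is the space of unparametrized complex geodesics of $\Omega$.
\end{theo}

So the global obstruction is first topological, then a condition of embeddability, and finally a condition of convexity.

\begin{coro}\label{co:2}
The boundary of a bounded, real analytic, strongly linearly convex domain of $\C^2$ has a complete filling. The boundary of a bounded, real analytic, strictly pseudoconvex, complete circular domain has one if and only if the domain is strongly convex. If $Y$ is not embeddable, or is not contactomorphic to the standard sphere, it has none.
\end{coro}

The metric comes from a property of the Kobayashi metric which requires neither analyticity nor dimension two.

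\begin{theo}\label{th:3}
Let $\Omega$ be a Lempert manifold of dimension $n$. Then $\kappa^*$ is smooth on $T^*\Omega-0$, and in canonical coordinates $(x^A)=(z,\xi)$,
\begin{equation}\label{eq:MA}
 \det\Big(\frac{\partial^2\kappa^*}{\partial x^A\partial\bar x^B}\Big)=\Big(-\frac14\Big)^{n}.
\end{equation}
The form $i\partial\db\kappa^*$ and the holomorphic symplectic form define a hypersymplectic structure, hence a Ricci-flat neutral metric. The discs $f_\xi$ are complex geodesics. Taken up to parametrization, they form a manifold $M^{4n-4}$ with a natural para-quaternionic K\"ahler metric of nonzero scalar curvature. For $n=2$ this metric is selfdual Einstein.
\end{theo}

Our arguments do not decide the Riemannian problem, since the twistor lines on that side have no real points.

The use of discs with boundary on a totally real submanifold, and of the leaf space of the $\alpha$-surfaces, comes from the work of LeBrun and Mason on Zollfrei conformal structures \cite{LM07}. The proof of Theorem \ref{th:3} combines Lempert's discs with the pencil of 2-forms of \cite{HKLR87} and with the neutral Swann bundle of \cite{DJS05}. For convex domains, the parametrization of geodesics by their boundary data, which reappears in Sections \ref{sec:inf} and \ref{sec:inv}, is due to Chang, Hu and Lee \cite{CHL88}; see also \cite{HW20}. The new tool is a holomorphic map from each twistor disc to a hyperbolic plane. Convexity and completeness follow because this map is a contraction. The converse follows by continuing it from infinity.

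Section \ref{sec:ball} describes the ball and rewrites $g_Y$ in terms of small stationary discs. Theorem \ref{th:3} is proved in Sections \ref{sec:discs} and \ref{sec:metric}. From then on $n=2$. We study the twistor space in Section \ref{sec:tw}, identify the infinity and prove completeness in Section \ref{sec:inf}, and reconstruct $\Omega$ from a filling in Section \ref{sec:inv}.

\section{The complex geodesics of the ball}\label{sec:ball}

We first describe stationary discs projectively. By (\ref{eq:stat}) and Hopf's lemma, the holomorphic function $\tf\cdot f'$ is positive on the circle. It is therefore a positive constant,
\[ c(u)=\tf\cdot f' , \]
which is invariant under (\ref{eq:rep}). Let $\pi:\PP T^*\Omega\to\Omega$ be the bundle of cotangent lines and $D$ its holomorphic contact distribution. Let $\hat Y=\{[\partial\rho(y)],\,y\in Y\}$, which is totally real \cite{Web78}. Then $\hat f=[u]$ is a disc of $\PP T^*\Omega$, with boundary on $\hat Y$, everywhere transverse to $D$. Conversely, such a disc becomes stationary under the normalization $\tf\cdot f'=1$. In particular $f$ determines $\tf$ up to a positive factor.

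For the ball $B\subset\C^2\subset\C P^2$, the complex geodesics are the intersections of $B$ with lines. The lift $\hat f(\zeta)$ is the line joining $f(\zeta)$ to the pole $d\in\C P^2-\bar B$ of the geodesic. So $M=\C P^2-\bar B$, and $\hat f$ is one half of the twistor line of $d$ in the flag manifold. Here
\[ \kappa^*(z,\xi)^2=(1-|z|^2)\big(|\xi|^2-|\xi\cdot z|^2\big), \]
and (\ref{eq:MA}) is easily checked at $z=0$. When $d$ tends to $y\in S^3$, the disc $f$ shrinks to $y$, while $\hat f$ converges to the fibre $\PP T^*_y$.

\subsubsection*{The small discs}
This degeneration occurs for every real analytic $Y^3$. Embed $Y$ as a hypersurface $\{\rho=0\}$ in a germ of complex surface $\Omega'$. If $Y=\partial\Omega$, then $\Omega'$ extends $\Omega$ across $Y$. A neighbourhood of $\hat Y$ in $\PP T^*\Omega'$ is a complexification $Y^\C$, on which $D$ complexifies the contact distribution $H$ of $Y$. The twistor space of \cite{Biq07} is obtained by gluing $\PP T^*\Omega'$ to its complex conjugate along $Y^\C$. The fibre $C_y=\PP T_y^*$ and its conjugate form a Legendrian curve with one node.

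We use the following results of \cite[Sections 4--6]{Biq07}. The deformations of these curves form a smooth complex 4-dimensional family, in which the nodal curves form a divisor $\{\eps=0\}\simeq Y^\C$. The node is smoothed as $z_+z_-=\eps$, with $C_y=\{z_-=0\}$ and real structure $z_-=\bar z_+$. For small $\eps\neq0$ the curves have normal bundle $\cO(1)\oplus\cO(1)$ and are transverse to the contact distribution. The metric $g_Y$ is the inverse twistor transform of the real curves with $\eps>0$, which are parametrized by $(y,\eps)\in Y\times(0,\eps_0)$.

Such a curve meets $\hat Y$ along the circle $|z_-|=\sqrt\eps$. Its half close to $C_y$, parametrized by $z_-=\sqrt\eps\,\zeta$, lies in $\PP T^*\Omega'$. It projects into $\{\rho<0\}$ by the maximum principle, so it is a stationary disc. We call it a \emph{small disc}.

The projection $\pi$ is constant on $C_y$, and it maps the other branch of the node to a curve tangent to a vector $X_y\neq0$ of $H_y$. Hence $\pi=y+z_-X_y+O(|z_-|^2+|\eps|)$ near $C_y$, and the small disc satisfies
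\begin{equation}\label{eq:small}
 f_{y,\eps}(\zeta)=y+\sqrt\eps\,\zeta X_y+O(\eps).
\end{equation}
This holds locally uniformly in $y$ and for $|\zeta|\leq2$, hence with all derivatives on $\bar\Delta$.

\section{The stationary discs}\label{sec:discs}

Let $\delta u=(\delta f,\delta\tf)$ be an infinitesimal variation of a stationary disc. On the circle $\delta f$ is tangent to $Y$, so $\zeta^{-1}\tf\cdot\delta f$ is imaginary. By reflection,
\begin{equation}\label{eq:var}
 \tf\cdot\delta f=\alpha+\beta\zeta-\bar\alpha\zeta^2,\qquad\beta\in i\R .
\end{equation}
Use coordinates near $f(0)$. Since $\delta c=\delta\tf\cdot f'+\tf\cdot\delta f'$, we have
\begin{equation}\label{eq:beta}
 \alpha=\tf(0)\cdot\delta f(0),\qquad
 \beta=\delta c+\tf'(0)\cdot\delta f(0)-\delta\tf(0)\cdot f'(0).
\end{equation}

We recall Lempert's theorem \cite{Lem81,Lem84}; see also \cite{KW12,Wan21}. In a smooth bounded strongly linearly convex domain, each $v\in T\Omega-0$ is tangent to a unique complex geodesic with $f'(0)\in\R_{>0}v$. This geodesic is stationary, and with the normalization $c=|v|$, the pair $(f,\tf)$ depends smoothly on $v$ up to the boundary. In a strongly convex domain every stationary disc arises in this way.

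\begin{lemm}\label{lem:convex}
A smooth bounded strongly linearly convex domain of $\C^n$ is a Lempert manifold.
\end{lemm}
\begin{proof}
We must show that $v\mapsto u(0)$ is a diffeomorphism onto $T^*\Omega-0$. Suppose that $\delta u(0)=0$. By (\ref{eq:beta}), $\alpha=0$, and $\beta=\delta c$ is both real and imaginary. So $\delta c=0$ and $\tf\cdot\delta f=0$. On the circle $\delta f$ is then complex tangent to $Y$. Writing $\tf=\zeta q\,\partial\rho$ with $q>0$, we get
\[ \Re\big(\zeta^{-1}\delta\tf\cdot\delta f\big)
 =q\Re\big(\rho_{zz}(\delta f,\delta f)+\rho_{z\bar z}(\delta f,\overline{\delta f})\big)\geq C|\delta f|^2 \]
with $C>0$. The left side has mean zero, because $\delta\tf\cdot\delta f$ has a double zero at $0$. Thus $\delta f=0$, and our map is a local diffeomorphism. It is homogeneous on each fibre, so it induces a covering of the simply connected sphere $S^{2n-1}$. Hence it is bijective.
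\end{proof}

Now let $\Omega$ be any Lempert manifold, and put $c(\xi)=c(u_\xi)$. The two operations give
\begin{equation}\label{eq:hom}
 c(t\xi)=|t|\,c(\xi)\quad(t\in\C^*),\qquad c(u_\xi(\zeta))=(1-|\zeta|^2)\,c(\xi).
\end{equation}
They also show that $\xi\mapsto u_\xi(\zeta)$ is a diffeomorphism of $T^*\Omega-0$ for each $\zeta\in\Delta$. Let $\lambda_\zeta$ be the pullback of $\lambda=\xi\cdot dz$ by this map.

The last two terms of $\beta$ in (\ref{eq:beta}) define a $(1,0)$-form on $T^*\Omega-0$. Since $\Re\beta=0$, this form is $-2\partial c$. Therefore
\begin{gather}
 2\,\partial c=f_\xi'(0)\cdot d\xi-\tf_\xi'(0)\cdot dz,\label{eq:ham}\\
 \lambda_\zeta=\lambda+\zeta(\db c-\partial c)-\zeta^2\bar\lambda.\label{eq:pencil}
\end{gather}

\begin{lemm}\label{lem:kob}
We have $c=\kappa^*$, so $c$ is convex on the fibres. The metric $\kappa$ is the norm dual to $c$, and the $f_\xi$ are complex geodesics.
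\end{lemm}
\begin{proof}
We use Ahlfors' method of supporting metrics, as in \cite{AP94}. Put $\|v\|=\max\{|\xi\cdot v|:c(\xi)=1\}$. If the maximum is attained at $\xi$, with $\xi\cdot v>0$, then (\ref{eq:ham}) and Lagrange's rule give $v=\|v\|f'_\xi(0)$. Hence $\kappa(v)\leq\|v\|$.

Let $\varphi:\Delta\to\Omega$ be holomorphic, and put $N(t)=\|\varphi'(t)\|$. Suppose $N(t_0)>0$, and let $\xi$ be maximizing for $\varphi'(t_0)$. Choose a holomorphic germ $\chi(t)$ in $T^*\Omega$ above $\varphi$, with $\chi(t_0)=\xi$ and $\chi'(t_0)=N(t_0)u_\xi'(0)$. Then
\[ N_0(t)=|\chi(t)\cdot\varphi'(t)|\big/c(\chi(t)) \]
satisfies $N_0\leq N$, with equality at $t_0$. The Laplacian of $\log c(\chi)$ at $t_0$ depends only on $\chi'(t_0)$. So (\ref{eq:hom}) gives
\begin{equation}\label{eq:supp}
 \partial_t\partial_{\bar t}\log N_0(t_0)=N(t_0)^2 .
\end{equation}
Ahlfors' lemma now yields $N(t)\leq(1-|t|^2)^{-1}$. Thus $\|\cdot\|=\kappa$.

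It follows that $\kappa^*\leq c$ and $\kappa(f_\xi'(0))\leq1$. Since $\xi\cdot f'_\xi(0)=c(\xi)$, both are equalities. By reparametrization, $f_\xi$ is an isometry at every point.
\end{proof}

\section{The Einstein metric}\label{sec:metric}

We finish the proof of Theorem \ref{th:3}. With $\omega=d\lambda$, equation (\ref{eq:pencil}) gives
\[ \omega_\zeta:=d\lambda_\zeta=\omega+2\zeta\,\partial\db c-\zeta^2\bar\omega . \]
Let $J$ be the standard matrix of $\omega$, and put $Q=(c_{A\bar B})$. The matrix of $\omega_\zeta$ is
\[ \begin{pmatrix}J&2\zeta Q\\-2\zeta Q^t&-\zeta^2J\end{pmatrix}. \]
It has rank $2n$, because $\omega_\zeta$ is a pullback of $\omega$ by a diffeomorphism. So the Schur complement of $J$ vanishes:
\begin{equation}\label{eq:Q}
 4\,Q^tJQ=-J .
\end{equation}
Taking Pfaffians gives (\ref{eq:MA}).

Since $Q$ is Hermitian, (\ref{eq:Q}) also says that the antilinear map $v\mapsto2J^{-1}Q\bar v$ is an involution. Together with the complex structure it generates an action of the split quaternions. The three associated 2-forms are closed. So they are parallel for the metric $G$ of $i\partial\db c$, which is hypersymplectic \cite{Hit90,DJS05}.

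The group $\operatorname{Aut}\Delta$ acts on $P=\{c=1\}$ by (\ref{eq:rep}). The action is proper, because $u_\xi(\zeta)$ leaves every compact set as $|\zeta|\to1$, locally uniformly in $\xi$. It is free, because a compact stabilizer consists of rotations about a point, and $f'\neq0$. Put $M=P/\operatorname{Aut}\Delta$. The group acts on the three 2-forms by the adjoint representation, so it preserves $G$.

Let $X_\mu$ be the generator associated with a vector field $\mu(\zeta)\partial_\zeta\in\mathfrak{su}(1,1)$, and let $R$ be the real Euler field. From (\ref{eq:rep}) and Cartan's formula,
\[ \lambda_\zeta(X_\mu)=c\,\mu(\zeta),\qquad
 \iota_{X_\mu}\omega_\zeta=\mu\,(\partial_\zeta\lambda_\zeta-dc)-\mu'\lambda_\zeta,\qquad
 \iota_R\omega_\zeta=\lambda_\zeta . \]
So the span of $R$ and the $X_\mu$ is complementary to
\[ \cH=\ker\lambda\cap\ker\partial c=\{\delta u:\ \delta c=0,\ \tf\cdot\delta f\equiv0\}, \]
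and is orthogonal to it for every $\omega_\zeta$. Hence $\cH$ is stable under the split quaternions, and it is the $G$-orthogonal of the orbits in $P$. The restriction $G|_\cH$ descends to a neutral metric $g$ on $M$.

The form $\lambda_\zeta\partial_\zeta$ is a principal connection on $P\to M$. Its horizontal space is $\cH$ and its curvature is $\omega_\zeta|_\cH\,\partial_\zeta$. This curvature embeds the adjoint bundle in $\Lambda^2T^*M$. The Levi-Civita connection of $g$ is the $\cH$-component of that of $G$, and $\omega_\zeta$ is parallel. So the embedding is parallel.

Thus $g$ is para-quaternionic K\"ahler, and the curvature of its bundle of 2-forms is a nonzero constant multiple of the tautological one. This means that the scalar curvature is nonzero. For $n=2$ the bundle is $\Lambda^2_-$, for a suitable orientation, and the curvature condition says that $W^-$ and the trace-free Ricci tensor vanish. Theorem \ref{th:3} is proved. For $n=2$ we multiply $g$ by the constant that gives it the scalar curvature of $g_Y$.

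\section{The twistors}\label{sec:tw}

We recall the twistor theory of a real analytic neutral selfdual Einstein manifold $(M,g)$ with nonzero scalar curvature \cite{LM07,DJS05}. Locally $TM=E\otimes S$, where $E$ and $S$ are bundles of real symplectic planes. The null planes $E\otimes s$ are the $\alpha$-planes, and they form a circle bundle $F=\PP(S)$. Their horizontal lifts are tangent to a foliation of $F$. Its leaves, the $\alpha$-surfaces, are totally geodesic, and every null geodesic lies in one of them.

The complement of $F$ in $\PP(S\otimes\C)$ is a complex contact threefold, whose contact distribution $D$ is horizontal. If a hemisphere $\Delta_m$ is chosen over each $m\in M$, we write $Z$ for their union. Along $\Delta_m$ one has $D=E_m\otimes\cO(1)$, and the vectors of $T_mM$ correspond to the sections
\begin{equation}\label{eq:sec}
 \zeta\longmapsto a+\zeta\bar a,\qquad a\in E_m\otimes\C .
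\end{equation}
The metric $g$ defines a Hermitian form of signature $(1,1)$ on $D$. Its null lines are the real lines of $E_m\otimes\C$. Up to a constant, it is the restriction to $D$ of a closed 2-form on $Z$, the curvature of the vertical tangent bundle.

Let $b$ be a submersion from an open subset of $F$ to a 3-manifold $Y$, whose fibres are pieces of $\alpha$-surfaces.

\begin{lemm}\label{lem:alpha}
The horizontal distribution descends to a plane field $H$ on $Y$. Along $b^{-1}(y)$, the bundle $E$ is flat, and $H_y$ is identified up to scale with its parallel sections.

Let $\cA\to Y$ be the affine bundle of lines transverse to $H$. The map $\tau$, sending a point of $F_m$ to the image under $db$ of the tangent line to $F_m$, is a local diffeomorphism to $\cA$. It is affine on each $\alpha$-surface.
\end{lemm}
\begin{proof}
Choose on $F$ a unimodular frame $(s_1,s_2)$ of $S$, with $s_1$ tautological. Write the solder form as $\sigma^1s_1+\sigma^2s_2$, and the connection of $S$ as $(A^i_j)$. The horizontal distribution is $A^2_1=0$, and the leaves are $\sigma^2=A^2_1=0$. The structure equations give
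\begin{gather*}
 d^\nabla\sigma^2+A^2_1\wedge\sigma^1+A^2_2\wedge\sigma^2=0,\\
 dA^2_1+2A^2_2\wedge A^2_1\in\R\,\sigma^2\wedge\sigma^2,\qquad
 dA^2_2+A^2_1\wedge A^1_2\in\R\,\sigma^1\wedge\sigma^2 .
\end{gather*}
By the last equation, we can arrange that $A^2_2=0$ along a given leaf. Then $s_1$ is parallel there.

Lift a vector of $T_yY$ along the leaf, and let $X$ and $T$ be the values of $\sigma^2$ and $A^2_1$ on the lift. The first two equations give
\[ dT=0,\qquad\nabla X=T\sigma^1 \]
along the leaf. So $H_y=\{T=0\}$ is well defined, and consists of the parallel sections of $E$. For a vector $v$ with $T=1$, the section $X$ is an affine chart of the leaf, with values in $H_y$. The tangent to $F_m$ is given by $\sigma^2=0$, so $\tau=[v-X]$.
\end{proof}

For the rest of this section, $\Omega$ is a Lempert surface with real analytic boundary, and $M$ is given by Theorem \ref{th:3}.

\begin{lemm}\label{lem:double}
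The metric of $M$ is real analytic, and $Z=\PP T^*\Omega$. The discs $\Delta_m$ are the $\hat f_\xi$. Evaluation on their boundary is a submersion $b:F\to Y$ as above, and $H$ is the contact distribution of $Y$.
\end{lemm}
\begin{proof}
Reflect a tubular neighbourhood of the immersed disc $\hat f$ across $\hat Y$. We obtain a rational curve $C$, transverse to $D$, in a germ of contact threefold with a real structure. Its normal bundle is $D|_C$, which has degree 2 since $\Lambda^2D|_C\simeq TC$.

The variations in $\cH$ give a 4-dimensional space of real sections of $D|_C$, which evaluates isomorphically at $\zeta=0$. This excludes $\cO(k)\oplus\cO(2-k)$ for $k\geq3$, which is not generated by its sections. It also excludes $\cO(2)\oplus\cO$, whose real sections form a 4-dimensional space containing a nonzero section that vanishes at $0$.

So the normal bundle is $\cO(1)\oplus\cO(1)$, and the inverse twistor construction applies \cite{DJS05}. Its antiselfdual forms are obtained by evaluating the differential of the contact form on normal sections. These are the forms $\omega_\zeta|_\cH$, so the resulting metric is $g$.
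\end{proof}

The vertical line bundle $V=\ker d\pi$ is contained in $D$. Along each disc it defines a holomorphic map
\[ w_m:\bar\Delta_m\longrightarrow\PP(E_m\otimes\C). \]

\begin{lemm}\label{lem:pos}
The image of $w_m$ lies in one of the two open hemispheres bounded by $\PP(E_m)$. The same holds for all sufficiently small discs of any compact real analytic strictly pseudoconvex $Y^3$.
\end{lemm}
\begin{proof}
On $\cH\simeq D$ the Hermitian form is a constant multiple of $\partial\db c$. It is semidefinite on $V$ by Lemma \ref{lem:kob}, so $w_m$ takes values in a closed hemisphere. On the boundary $V$ is $T^{0,1}Y\subset H\otimes\C$, which is not real. The maximum principle concludes.

In suitable coordinates, any $Y$ coincides locally with the boundary of a smooth strongly convex domain. The small discs are stationary for this domain, so they belong to its Lempert family, and the same proof applies.
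\end{proof}

Choose a basis $(e,\bar e)$ of $E_m\otimes\C$ in which $w_m=[e+w\bar e]$ with $|w|<1$ on $\bar\Delta$.

\begin{lemm}\label{lem:ball}
The Kobayashi indicatrices of $\Omega$ are strongly convex, $\Omega$ is a Stein surface diffeomorphic to a ball, and every complex geodesic is one of the $f_\xi$.
\end{lemm}
\begin{proof}
Let $\delta u\in\cH$ be nonzero, with $\delta f(0)=0$. Write $a=a_1e+a_2\bar e$ in (\ref{eq:sec}). The variation $\delta f$ is the image of this section in $D/V$, and is represented by
\[ (a_2+\zeta\bar a_1)-w(\zeta)(a_1+\zeta\bar a_2). \]
Its vanishing at $0$ gives $|a_2|<|a_1|$. The two brackets have the same nonzero modulus on the circle. By Rouch\'e's theorem, the zero at $0$ is simple and is the only zero in $\bar\Delta$. Since $\tf\cdot\delta f=0$, the vectors $\delta f'(0)$ and $\delta f(\zeta)$, $\zeta\neq0$, are transverse to the complex line of $f'$.

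Fix $z\in\Omega$. The tangent space to the sphere $P_z$ is spanned by these variations and by the rotation of the disc. So $\xi\mapsto f_\xi'(0)$ is an immersion of $P_z$. By (\ref{eq:ham}) this map is the gradient of the convex function $c$. Hence $P_z$ is strongly convex, and so is its polar, the Kobayashi indicatrix.

Likewise $(r,\xi)\mapsto f_\xi(r)$ is a local diffeomorphism on $(0,1]\times P_z$, and it is a system of polar coordinates near $r=0$. So it defines a covering of $\bar\Omega$ by a closed ball. By Brouwer's theorem the covering is trivial. A compact curve in the strictly pseudoconvex surface $\Omega$ would have negative self-intersection, so there is none, and $\Omega$ is Stein by Grauert's theorem.

Finally let $\varphi$ be a complex geodesic, and return to the proof of Lemma \ref{lem:kob}. The maximizing covector $\xi(t)$ is now unique and smooth in $t$. The function $\log N-\log N_0$ is nonnegative and vanishes at $t_0$. By (\ref{eq:supp}) its Laplacian vanishes there, hence so does its Hessian. By strong convexity it dominates a multiple of the squared distance between $[\xi(t)]$ and $[\chi(t)]$.

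So $t\mapsto[\xi(t)]$ is everywhere tangent to the fibres of $Z\to M$, and lies in one of them. Thus $\varphi=f_\xi\circ\phi$, where $\phi$ is a holomorphic isometry of $\Delta$, that is, an automorphism.
\end{proof}

\section{The neighbourhood of infinity}\label{sec:inf}

We keep the same $\Omega$ and $M$, and prove that (3) implies (2) in Theorem \ref{th:1}.

\begin{lemm}\label{lem:end}
The manifold $M$ is a filling of $Y$.
\end{lemm}
\begin{proof}
Fix $y\in Y$. Since $\Omega$ is Stein, Forn\ae ss's embedding theorem \cite{For76} gives a holomorphic function $\psi_1$ near $\bar\Omega$, with $\psi_1(y)=0$ and $\Re\psi_1\leq-C\,d(\cdot,y)^2$ on $\bar\Omega$ for some $C>0$. Complete it to a holomorphic map $\psi:\bar\Omega\to\C^2$ which is a chart at $y$.

In this chart $Y$ is strongly convex at $y$. For $y'\in Y$ near $y$, the whole of $\psi(\Omega)$ lies strictly on one side of the real tangent hyperplane at $\psi(y')$. Near $y$ this follows from convexity, and away from $y$ from the inequality on $\Re\psi_1$.

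Write a small disc near $y$ in this chart, and let $z\in\Omega$. Then $\zeta^{-1}\tf(\zeta)\cdot(\psi(z)-f(\zeta))$ has negative real part on the circle. So $\tf\cdot(\psi(z)-f)$ has exactly one zero in $\Delta$. As in \cite{Lem84}, this zero is a holomorphic function of $z$ and a left inverse of $f$. Hence $f$ is a complex geodesic of $\Omega$, and it belongs to the family by Lemma \ref{lem:ball}.

The small discs therefore give an open embedding of $Y\times(0,\eps_0)$ in $M$, for small $\eps_0$. It is isometric for $g_Y$ by Lemma \ref{lem:double}, and by (\ref{eq:small}) its image is a neighbourhood of an end. The oriented manifold $M$ is homotopy equivalent to $Z=\PP T^*\Omega$, hence to $S^2$. So $H^1_c(M)=H_3(M)=0$, and $M$ has no other end.
\end{proof}

By (\ref{eq:small}), the tangent to the boundary of a small disc tends to $H$ as $\eps\to0$. So the local diffeomorphism $\tau:F\to\cA$ is proper, and is a covering. By Lemma \ref{lem:alpha}, each $\alpha$-surface is affinely isomorphic to a plane. Hence the null geodesics are complete.

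For the other geodesics we use an auxiliary Riemannian metric $h$ on $Z$. A point $\zeta\in\Delta_m$ defines a Euclidean structure of unit volume on $S_m$, and $w_m(\zeta)$ defines one on $E_m$. On $D\simeq E_m\otimes S_m$, let $h$ be their tensor product. On the fibres of $Z\to M$, let $h$ be the Poincar\'e metric, and declare the two spaces orthogonal. We measure variations of $w$ in the Poincar\'e metric of its hemisphere.

\begin{lemm}\label{lem:bounds}
There are constants $k<1$ and $C$ such that:
\begin{enumerate}
\item each $w_m$ is $k$-Lipschitz;
\item the horizontal covariant derivative of $w$ satisfies $|\nabla w|_h\leq C$;
\item $|d\log(-\rho\circ\pi)|_h\leq C$.
\end{enumerate}
In particular $h$ is complete.
\end{lemm}
\begin{proof}
First let $m$ range over a compact set. The first bound follows from Schwarz's lemma and Lemma \ref{lem:pos}. The others need only be checked near the boundary of the disc.

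Put $r=1-|\zeta|$ and $\zeta_0=\zeta/|\zeta|$. A horizontal $h$-unit vector has the form $r^{-1/2}X_1+r^{1/2}X_2$, where $X_1,X_2$ are bounded and $X_1$ lies in the $\alpha$-plane of $\zeta_0$. On $F$ the line $w=T^{0,1}Y$ is parallel along $\alpha$-surfaces, by Lemma \ref{lem:alpha}. So $\nabla_{X_1}w=O(r)$ at $\zeta$, and $|\nabla w|_h=O(r^{1/2})$.

Similarly, the variation $\delta f$ attached to $X_1$ vanishes at $\zeta_0$. So a horizontal unit vector gives $\delta f(\zeta)=O(r^{1/2})$. It also satisfies $\tf\cdot\delta f=0$, and $\partial\rho(f(\zeta))$ is proportional to $\tf(\zeta)$ up to $O(r)$. Hence $d\rho(\delta f)=O(r^{3/2})$. A vertical unit vector changes $\rho\circ\pi$ at rate $O(r)$. Since $-\rho\circ\pi$ is comparable to $r$, the third bound follows.

Now let $m=(y,\eps)$ tend to infinity. Choose coordinates at $y$ in which $\rho$ is a positive multiple of $\Re z_2+|z_1|^2$, up to terms of parabolic weight at least three. Rescale them to $(z_1/\sqrt\eps,z_2/\eps)$, and divide $\rho$ by $\eps$. The hypersurface converges to the boundary of the Siegel model of the ball.

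By (\ref{eq:small}), the rescaled discs subconverge smoothly to a nonconstant disc. Their lifts converge too, because $\tf$ is proportional to $\partial\rho/(\partial\rho\cdot f')$ on the circle. The limit is a stationary disc of the model, with doubled normal bundle $\cO(1)\oplus\cO(1)$. By stability of such curves, the families of nearby discs converge smoothly, together with $g$ and $w$. The three quantities are invariant under rescaling, so the bounds for compact sets apply uniformly.

Finally $\pi$ is proper, so the third bound makes $h$ complete.
\end{proof}

Let $m(t)$ be a non-null geodesic, and trivialize $E$ and $S$ along it by parallel transport. Its velocity is a constant invertible element of $E\otimes S$. This element identifies the Euclidean structures on $S$ with those on $E$. Then $w_{m(t)}$ becomes a $k$-contraction of the hyperbolic plane, with a unique fixed point $\zeta(t)$, smooth in $t$.

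At $(m(t),\zeta(t))$ the $h$-norm of $\dot m$ is constant. Lemma \ref{lem:bounds} gives $|\dot\zeta|\leq k|\dot\zeta|+C'$. So this curve of $Z$ has bounded speed, and on a finite interval it stays in a compact set. Then $\dot m$ stays in a compact subset of $TM$, and the geodesic extends. This proves (2).

\section{The inverse construction}\label{sec:inv}

Obviously (2) implies (1). Let now $M$ be a filling of $Y$ whose null geodesics are complete. Over the collar, the small discs define the maps $b$ and $\tau$ of Lemma \ref{lem:alpha}.

\begin{lemm}\label{lem:F}
The map $b$ extends to a real analytic fibration $F\to Y$, whose fibres are the $\alpha$-surfaces and are planes.
\end{lemm}
\begin{proof}
By (\ref{eq:small}), $\tau(y,\eps,\zeta)$ tends to infinity in $\cA$ as $\eps\to0$. It does so in the direction $i\zeta X_y$, which turns once around $H_y$ with $\zeta$. So $\tau$ restricts to a proper local diffeomorphism of degree one, hence a diffeomorphism, from a neighbourhood of infinity in $F$ onto the complement $\cA^\infty$ of a large disc bundle in $\cA$.

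The inverse map embeds the annulus $\cA^\infty_y$ affinely in an $\alpha$-surface $L_y$. This surface is flat and complete, so its universal cover is an affine plane. The annulus has a global affine chart, so its holonomy is trivial and it lifts to that plane. Hence the embedding extends to an affine covering $\cA_y\to L_y$.

This covering is injective outside a disc. A nontrivial deck transformation would identify two distinct points outside that disc, so the covering is trivial. Moreover $L_y\neq L_{y'}$ for $y\neq y'$, because the exteriors of two discs in a plane always meet.

We obtain an injective map $\cA\to F$, which is continuous because it is given by the geodesic flow. It is open by invariance of domain, and proper because $\cA-\cA^\infty$ is compact. Since $F$ is connected, it is bijective. The resulting projection $F\to Y$ is constant on the leaves and is an analytic submersion near infinity. By transport along the leaves it is one everywhere.
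\end{proof}

The circles $F_m$ are mapped transversally to the cooriented plane field $H$. So they are oriented, and this selects a hemisphere $\Delta_m$, which over the collar is the small disc. Thus $Z$ is globally defined.

Extend $b$ holomorphically in the variable $\zeta$. This gives a map $\Phi$ from a neighbourhood of $F$ to $Y^\C\subset\PP T^*\Omega'$. The identities which say that $b$ is constant on $\alpha$-surfaces, and maps horizontal vectors to $H$, depend holomorphically on $\zeta$. So they persist: near $F$, the map $\Phi$ is a holomorphic contact map on $Z$. It is a local biholomorphism there, since $b$ is a submersion.

Over the collar, $\Phi$ is given on the whole of each $\Delta_m$ by the small disc. Hence $\Phi$ is a local biholomorphism on an open set $\cU\subset Z$ with compact complement. By transversality to $H$ and the choice of hemisphere, we may assume that $\rho\circ\pi\circ\Phi<0$ on $\cU$. This function tends to zero at infinity in $Z$.

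\begin{lemm}\label{lem:V}
The line field $V=\ker d(\pi\circ\Phi)$ extends to a holomorphic line subbundle of $D$ over $Z$, on which the Hermitian form is definite.
\end{lemm}
\begin{proof}
For every $m\in M$, the field $V$ defines $w_m$ near $\partial\Delta_m$. On the circle it is $T^{0,1}Y$, which is not real. In a local analytic frame of $E$, it is therefore a function $w(m,\zeta)$ with $|w|<1$ for $|\zeta|=1$.

This function extends holomorphically to $\Delta_m$ exactly when its negative Fourier coefficients vanish. In that case $|w|<1$ on the disc, so the property does not depend on the frame. The Fourier coefficients are analytic in $m$, and they vanish near infinity by Lemma \ref{lem:pos}. Since $M$ is connected, they vanish everywhere.

The extension is real analytic by Cauchy's formula. It is holomorphic on $\cU$, hence on all of $Z$. The inequality $|w|<1$ is the definiteness.
\end{proof}

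\begin{lemm}\label{lem:fib}
The leaves of $V$ are rational curves. Their space $\Omega$ is the interior of a compact complex surface with strictly pseudoconvex boundary $Y$, and $Z=\PP T^*\Omega$.
\end{lemm}
\begin{proof}
Choose a compact set $K\subset Z$ whose interior contains $Z-\cU$. Let $\delta>0$ be small, and in particular smaller than the minimum of $|\rho\circ\pi\circ\Phi|$ on $\partial K$. Put
\[ \Omega_\delta=\{-\delta<\rho<0\},\qquad
 \cU_\delta=\{x\in Z-K:\ \pi\Phi(x)\in\Omega_\delta\}. \]
Then $\cU_\delta$ has compact complement, and $\Phi:\cU_\delta\to\PP T^*\Omega_\delta$ is proper. So it is a finite covering. Each component of $\cU_\delta$ goes to infinity and $Z$ has one end, so $\cU_\delta$ is connected.

The fibres of $\pi$ are simply connected, so this covering comes from a connected covering of $\Omega_\delta$, that is, of $Y$. By continuity, $b:F\to Y$ lifts to the latter. But $b$ is a homotopy equivalence by Lemma \ref{lem:F}, so the covering is trivial. Thus $\cU_\delta=\PP T^*\Omega_\delta$, and the leaves in $\cU_\delta$ are spheres.

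The union of the spherical leaves is open, by Reeb stability. Let $W$ be its component containing $\cU_\delta$. The closed 2-form of Section \ref{sec:tw} has the same integral on all leaves in $W$, and by Lemma \ref{lem:V} it does not vanish on $V$. So the leaves of $W$ in the compact saturated set $Z-\cU_\delta$ have bounded area.

Leaves in a compact set have bounded geometry. These spheres therefore have bounded diameter, and form a relatively compact family of immersions. A limit is a holomorphic covering of a leaf by a sphere, so this leaf is a sphere. Hence $W$ is closed, and $W=Z$.

We obtain a holomorphic $\PP^1$-bundle $Z\to\Omega$, where $\Omega$ contains $\Omega_\delta$ with compact complement. Since $V\subset D$, the distribution $D$ defines a bundle map $Z\to\PP T^*\Omega$. The contact condition makes it an immersion on each fibre, so it is an isomorphism. It agrees with $\Phi$ on $\cU_\delta$.
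\end{proof}

The discs $\Delta_m$ are now discs of $\PP T^*\Omega$ transverse to $D$. Through $\Phi$ they extend smoothly to the boundary, with values in $\hat Y$. So they are stationary, and exactly one passes through each point of $\PP T^*\Omega$. With all their parametrizations and normalizations, they make $\Omega$ a Lempert surface. This proves (3).

By Lemmas \ref{lem:double} and \ref{lem:ball}, $M$ is the space of complex geodesics of $\Omega$, with the metric of Theorem \ref{th:3}. A Stein surface with strictly pseudoconvex boundary is determined by that boundary, by Hartogs' theorem. Hence $M$ is unique, and Theorem \ref{th:1} is proved.

It remains to deduce Corollary \ref{co:2}. The first assertion follows from Lemma \ref{lem:convex}. A pseudoconvex complete circular domain is its own Kobayashi indicatrix at the origin \cite{Bar83}. If its boundary has a complete filling, the domain is the surface $\Omega$ of Theorem \ref{th:1}, so it is strongly convex. Finally, the boundary of a Stein ball is embeddable, and its contact structure is the standard one \cite{Eli92}.

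\end{document}
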